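\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{result}{Main result}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{assum}{Assumption}
\newtheorem{exam}[theo]{Example}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\bE}{\mathbb E}\newcommand{\bP}{\mathbb P}\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}\newcommand{\bD}{\mathbb D}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}\newcommand{\cK}{\mathcal K}
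\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\fb}{\mathfrak b}\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}\newcommand{\osc}{\operatorname{osc}}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}

\title{A Stroock--Varadhan theorem for stochastic Volterra equations with rough kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove uniqueness in law for multidimensional stochastic Volterra equations (SVEs) whose diffusion matrix is merely continuous and non-degenerate and whose drift is merely measurable and locally bounded. The kernel is completely monotone with a power-type singularity, and every fractional kernel with Hurst index in $(0,\frac12)$ is allowed. No modulus of continuity is required, so for these kernels the known balance condition disappears entirely. The proof renormalizes the diffusion matrix scale by scale and controls the resulting Hessians by Carleson measure estimates and the John--Nirenberg inequality.
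\end{abstract}

\noindent\textbf{Keywords:} Stochastic Volterra equation; uniqueness in law; martingale problem; regularization by noise; Carleson measure.

\section{Introduction}

This paper concerns the $\bR^n$-valued stochastic Volterra equation (SVE)
\begin{equation}\label{SVE}
X_t=x(t)+\int_0^tK(t-s)b(s,X_s)\dd s+\int_0^tK(t-s)\sigma(s,X_s)\dd W_s,\qquad t>0,
\end{equation}
driven by a $d$-dimensional Brownian motion $W$. The guiding example is the fractional kernel $K(t)=c\,t^{\alpha-1}$ with $\alpha\in(\frac12,1)$, whose Hurst index is $\alpha-\frac12$. For $K\equiv1$, Stroock and Varadhan \cite{SV} proved that continuity and non-degeneracy of $\sigma\sigma^\top$ suffice for uniqueness in law. We show that the same is true for rough kernels.

\begin{result}[Rough statement of Theorem \ref{main}]
Let $K$ be completely monotone, with a singularity at zero of order between $t^{-\gamma_-}$ and $t^{-\gamma_+}$, where $0<\gamma_-\le\gamma_+<\frac12$. If $\sigma\sigma^\top$ is continuous and positive definite, $b$ is measurable, and $b$ and $x$ are locally bounded, then uniqueness in law holds for \eqref{SVE}. Under linear growth there is a weak solution.
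\end{result}

The closest earlier results are the following.
\begin{itemize}
\item \underline{Uniqueness in law under a balance condition.} Hamaguchi \cite{Ha} proved weak well-posedness for completely monotone kernels, uniformly continuous $b$ and uniformly elliptic $\sigma$, using a Markovian lift and the coupling method of Kulik and Scheutzow \cite{KS}. He assumed a balance condition between $K$ and $\sigma$. For the fractional kernel it requires $\sigma$ to be $\gamma$-H\"older with $\alpha\gamma>\frac12$, so $\gamma\to1$ as the Hurst index tends to zero. He raised the question whether this condition can be dropped.
\item \underline{Pathwise uniqueness and its failure.} In dimension one, $\alpha\gamma>\frac12$ gives pathwise uniqueness \cite{MS,PS}. Below this threshold pathwise uniqueness fails for power coefficients, which vanish at the origin \cite{Hu1,Ne,XZ,Hu2}.
\item \underline{Weak existence and affine coefficients.} Weak solutions exist for continuous coefficients \cite{ACLP}. For affine equations, uniqueness in law follows from transform formulas \cite{ALP}.
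\item \underline{The stochastic heat equation.} For the scalar heat equation with non-degenerate multiplicative white noise, Han \cite{Han1,Han2} obtained uniqueness in law first for H\"older exponents above $\frac23$ and then for every positive exponent. The second proof uses a Gaussian expansion whose depth depends on the exponent.
\end{itemize}
We know of no previous result for \eqref{SVE} with a singular kernel and a general non-degenerate $\sigma$ outside the balance condition. Our theorem needs neither H\"older nor Dini continuity. It does not contain all of \cite{Ha}: that paper also treats regular and borderline kernels, and unbounded $\sigma$ together with unbounded $x$. See Section \ref{remarks}.

We describe the idea. As in \cite{SV}, we localize so that $\sigma\sigma^\top=a_0+h$ with $h$ small, and perturb around the Gaussian model with covariance $a_0$. The state variable is the forward curve, as in Viens and Zhang \cite{VZ}. The Hessian $\Gamma$ of a value function formally solves $\Gamma=\Gamma_0+\cT(h:\Gamma)$, where $\cT$ is a singular integral on the space of curves. Uniqueness follows if $\Gamma$ is square integrable along any solution, with a bound depending only on $\|h\|_\infty$. In finite dimensions this comes from the Calder\'on--Zygmund inequality. Here there is no Lebesgue measure on the state space, and we proceed in three steps.
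\begin{enumerate}
\item Girsanov's theorem lets us extend functionals holomorphically in the direction of future drifts. Then $\cT$ can be iterated without loss of derivatives.
\item We eliminate the time scales one at a time, which replaces $h$ by effective operators. At each scale the correction is a spatial divergence, which is square summable in the Carleson sense, plus a remainder which is summable in that sense.
\item Such divergences cancel along every martingale with covariance near $a_0$. Hence $\log(1+|\Gamma|)$ has small mean oscillation, and the John--Nirenberg inequality gives the bound.
\end{enumerate}
The Carleson estimates are modelled on the harmonic analysis of \cite{CMM,FKP}, and the use of a logarithm in the last step goes back to Moser \cite{Mo}.

Section \ref{sol} fixes the solution concepts, Section \ref{results} states the results, and Section \ref{proof} proves them. A Gaussian decoupling lemma is proved in the Appendix.

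\subsection*{Notations}
For matrices, $A:A'=\sum A_{pq}A'_{pq}$. Tensor indices are suppressed, and $\nabla\cdot J$ denotes $\sum_p\partial_pJ^p$. We write $[\nabla,\cC]=\nabla\cC-\cC\nabla$ for an operator $\cC$. Expectations of suprema over uncountable sets are outer expectations.

\section{Solution concepts for SVEs and forward curves}\label{sol}

\begin{assum}\label{kernel}
$K:(0,\infty)\to(0,\infty)$ is completely monotone, and there are $0<\gamma_-\le\gamma_+<\frac12$ and $c_K\ge1$ such that
\begin{equation}\label{scaling}
c_K^{-1}(t/s)^{\gamma_-}\le K(s)/K(t)\le c_K(t/s)^{\gamma_+}\qquad\text{for }0<s\le t\le1.
\end{equation}
\end{assum}

This covers $t^{\alpha-1}$ and $e^{-\beta t}t^{\alpha-1}$ for $\alpha\in(\frac12,1)$ and $\beta>0$, their finite positive combinations, and all completely monotone kernels that are regularly varying at zero with index in $(-\frac12,0)$.

Let $b,\sigma,x$ be Borel. We absorb the forcing term by writing
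\[
b_x(t,y)=b(t,x(t)+y),\qquad\sigma_x(t,y)=\sigma(t,x(t)+y),\qquad a_x=\sigma_x\sigma_x^\top.
\]

\begin{defi}
A \emph{weak solution} of \eqref{SVE} consists of a filtered probability space, a Brownian motion $W$ on it, and a process $X$ satisfying \eqref{SVE} for which $Y=X-x$ is continuous and adapted. \emph{Uniqueness in law} means that $Y$ has the same law for all weak solutions.
\end{defi}

Put $Z_t=\int_0^tb_x(s,Y_s)\dd s+\int_0^t\sigma_x(s,Y_s)\dd W_s$. The \emph{forward curve} of $Z$ at time $t$ is
\begin{equation}\label{forward}
\Theta_t(u)=\int_0^tK(u-w)\dd Z_w=K(u)Z_t+\int_0^tK'(u-w)(Z_w-Z_t)\dd w,\qquad u\ge t.
\end{equation}
Thus $Y_t=\Theta_t(t)$. Fix $\beta_0\in(\gamma_+,\frac12)$, and let $\Omega$ be the closure of the smooth paths starting at zero in the local $\beta_0$-H\"older topology. Under the hypotheses below $Z\in\Omega$ a.s., and the last expression in \eqref{forward} is continuous in $(t,u,Z)$.

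\begin{rem}\label{L2}
In \cite{Ha} solutions are only required to be locally square integrable. Under the growth condition \eqref{growth} below the two notions agree. Indeed, write $\sigma_x(s,Y_s)=\hat\sigma_s(1+|Y_s|)$ and $b_x(s,Y_s)=\hat b_s(1+\beta(s)+|Y_s|)$ with $\hat\sigma,\hat b$ predictable and bounded on $[0,T]$. Then $Y$ solves a Lipschitz equation with random coefficients. By stopping and Gronwall's lemma it equals the Picard solution, which has bounded moments of all orders and a continuous version.
\end{rem}

\section{Main results}\label{results}

\begin{theo}\label{main}
Let Assumption \ref{kernel} hold. Suppose that for every $R>0$ the following hold on the set $\{0<t\le R,\ |y|\le R\}$:
\begin{itemize}
\item[(i)] $c_RI\le a_x(t,y)\le c_R^{-1}I$ for some $c_R>0$;
\item[(ii)] $a_x(t,y)$ is continuous in $y$, uniformly in $(t,y)$;
\item[(iii)] $|b_x(t,y)|\le\beta_R(t)$ for some $\beta_R\in L^2(0,R)$.
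\end{itemize}
Then the law of $Z$ is the same for all weak solutions of \eqref{SVE}. In particular, uniqueness in law holds. A weak solution exists if, in addition, for every $T$ there are $C_T$ and $\beta\in L^2(0,T)$ with
\begin{equation}\label{growth}
|b_x(t,y)|\le\beta(t)+C_T|y|,\qquad|\sigma_x(t,y)|\le C_T(1+|y|)\qquad(t\le T).
\end{equation}
\end{theo}

Two special cases with time-independent coefficients follow at once.

\begin{cor}
Let Assumption \ref{kernel} hold and let $x$ be locally bounded on $[0,\infty)$. If $\sigma\sigma^\top$ is continuous and positive definite at every point, and $b$ is Borel and locally bounded, then uniqueness in law holds for \eqref{SVE}. If $b$ and $\sigma$ have linear growth, then \eqref{SVE} is weakly well-posed.
\end{cor}

\begin{cor}\label{singular}
Let Assumption \ref{kernel} hold and let $x\in L^2_{\rm loc}([0,\infty))$, for instance $x(t)=K(t)x_0$. If $\sigma\sigma^\top$ is bounded, uniformly continuous and uniformly elliptic, and $b$ is Borel with linear growth, then \eqref{SVE} is weakly well-posed.
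\end{cor}

Whenever the theorem applies, the lifted equation of \cite{Ha} also has uniqueness in law, because its solution is a fixed functional of $Z$.

\begin{exam}
For every $\alpha\in(\frac12,1)$ the scalar equation
\[
X_t=\int_0^t(t-s)^{\alpha-1}\operatorname{sign}(X_s)\dd s+\int_0^t(t-s)^{\alpha-1}\Big(1+\frac1{\log\log(e^e+1/|X_s|)}\Big)\dd W_s
\]
is weakly well-posed. Its drift is discontinuous and its diffusion coefficient is not Dini continuous.
\end{exam}

\section{Proof of the main theorem}\label{proof}

Until Section \ref{final} we assume that \eqref{scaling} holds for all $0<s\le t<\infty$. We fix a Borel function $a_0(t)$ with values in symmetric matrices and $c_{\rm UE}I\le a_0\le c_{\rm UE}^{-1}I$. Constants $c,C$ depend only on $n,c_{\rm UE},c_K,\gamma_\pm$, and $\ep>0$ is sufficiently small in terms of the same quantities.

We call a continuous martingale $M$ with $M_0=0$ \emph{admissible} if
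\[
\dd\langle M\rangle_t=(a_0(t)+\tilde h_t)\dd t\qquad\text{with }|\tilde h_t|\le\ep.
\]
We write $\Theta_t$ for its forward curve, $\zeta_t=(t,\Theta_t)$ and $Y_t=\Theta_t(t)$. The core of the paper is the following local statement.

\begin{prop}\label{local}
Let $a(t,y)$ be Borel and continuous in $y$ uniformly in $(t,y)$, with $|a(t,y)-a_0(t)|\le\ep$. For each $t<1$, the law of $\Theta_t$ is the same for all admissible $M$ with $\dd\langle M\rangle_s=a(s,Y_s)\dd s$.
\end{prop}

\subsection{Preliminaries}

\subsubsection*{Scales and drifts}
Put $\tau_k=2^{-10k}$, $\lambda=2^{-5}$, $\ell_k=\sqrt{\tau_k}K(\tau_k)$, and
\[
\rho=2^{-\min\{10\gamma_-,\,5(1/2-\gamma_+)\}}\in[\lambda^{1/2},1).
\]
By \eqref{scaling},
\begin{equation}\label{gain}
\ell_j/\ell_k+\lambda^{j-k}\ell_k/\ell_j\le C\rho^{j-k}\qquad(j\ge k).
\end{equation}
Also $|K^{(q)}(t)|\le C_qt^{-q}K(t)$, $\int_0^tK\le CtK(t)$ and $\int_0^tK^2\asymp tK(t)^2$.

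Since $K$ is completely monotone and unbounded, there is a completely monotone $K^\sharp$ with $K^\sharp*K=1$ \cite[Theorem 5.5.4]{GLS}. Monotonicity gives $\int_0^tK^\sharp\le1/K(t)$ and $|(K^\sharp)^{(q)}(t)|\le C_qt^{-q-1}/K(t)$. For a function $\phi$ on $[t,\infty)$, called a \emph{drift}, we write $K*\phi(u)=\int_t^uK(u-w)\phi(w)\dd w$.

\begin{lemm}\label{spread}
Let $s=t+\tau$. There are drifts $\psi_r$, $r\in[t,t+\tau/4]$, and $\psi_*$, vanishing before $t+\tau/2$, such that $K*\psi_r=K(\cdot-r)$ and $K*\psi_*=1$ on $[s,\infty)$, and
\[
|\psi_r(w)|+\tau|\partial_r\psi_r(w)|\le C\tau^{1/2}(w-t)^{-3/2},\qquad\sqrt\tau K(\tau)|\psi_*(w)|\le C(w-t)^{-1/2}.
\]
\end{lemm}

\begin{proof}
Let $\vartheta$ be $0$ before $t+\tau/2$, $1$ after $s$, and linear in between. Put $\psi_r=K^\sharp*(\vartheta K(\cdot-r))'$ and $\psi_*=K^\sharp*\vartheta'$. For $w-t\le2\tau$ the bounds follow from $\int_0^{2\tau}K^\sharp\le1/K(2\tau)$. For $w-t>2\tau$ we have $|\psi_*(w)|\le K^\sharp((w-t)/2)$ and
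\[
\psi_r(w)=-\int_0^{s-r}(K^\sharp)'(w-r-u)\,(1-\vartheta(r+u))K(u)\dd u.
\]
This is at most $C\tau K(\tau)/((w-t)^2K(w-t))$, and $\partial_r$ costs a factor $C/\tau$. Now use $\gamma_+<\frac12$.
\end{proof}

\subsubsection*{States and functionals}
For a positive function $R$, let $\bD[R]$ be the set of \emph{states}
\[
\zeta=(t,\Theta),\qquad\Theta=\theta+\ii K*\phi,\qquad\sup_{w>t}|\phi(w)|/R(w-t)<1.
\]
Here $t\ge0$, $\theta:[t,\infty)\to\bR^n$ is continuous, and $\phi$ is a real drift. Note that $\Theta(t)$ is real. We use the domains
\[
\bD_i=\bD[u^{-1/2}+\tau_i^{-1/2}],\qquad\bD_*=\bD[u^{-1/2}],\qquad\bD_{**}=\bD[\tfrac12u^{-1/2}].
\]
A \emph{domain of level $k$} is $\bD_*$, $\bD_{**}$, or $\bD_i$ with $i\le k$.

Let $\cX(\bD[R])$ be the class of bounded measurable functionals $\Phi$ with the following property. For each real $\theta$, the map $\phi\mapsto\Phi(t,\theta+K*\phi)$ is holomorphic along complex lines in the tube
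\[
\{\sup|\phi|/R<\infty,\ \sup|\im\phi|/R<1\}.
\]
Such a functional is determined by its values at real states. Every bounded Borel $f(t,y)$ defines one, namely $f(t,\Theta(t))$, which we also denote by $f$. It is constant in the drift directions, and this is why no smoothness of $f$ is needed.

Let $B$ be the Gaussian martingale with covariance density $a_0$. At real states put
\[
P_\tau\Phi(t,\Theta)=\bE\,\Phi\Big(t+\tau,\ \Theta+\int_t^{t+\tau}K(\cdot-w)\dd B_w\Big).
\]
This is a semigroup. Let $\nabla$ be the derivative under adding a constant to the curve; it commutes with $P_\tau$. Let $D$ be the derivative in the direction $K(\cdot-t)$. We apply $D$ only to $P_\tau\Phi$, which depends only on $\Theta|_{[t+\tau,\infty)}$.

For a $\bC^n$-valued $\nu$ in the dual of $C^1([t,t'])$, put $K*\nu(u)=\langle\nu,K(u-\cdot)\rangle$ for $u>t'$, and
\[
\|\nu\|_k=\tau_k^{-1/2}\sup\{|\langle\nu,f\rangle|:\|f\|_\infty+\tau_k\|f'\|_\infty\le1\}.
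\]
For states with $t'\ge t$ define the directed distance
\[
d_k(\zeta,\zeta')=\Big(\frac{t'-t}{\tau_k}\Big)^{1/2}+\frac{t'-t}{\tau_k}+\inf\{\|\nu\|_k:\Theta'=\Theta+K*\nu\text{ on }(t',\infty)\}.
\]
It is $+\infty$ if $t'<t$ or if there is no such $\nu$. It satisfies the triangle inequality, and $d_k\le\lambda^{j-k}d_j$ for $j\ge k$. For admissible $M$ and $s\le C\tau_k$, the variable $(\tau_k/s)^{1/2}d_k(\zeta_t,\zeta_{t+s})$ has Gaussian tails given $\cF_t$.

A \emph{$k$-weight of rate $A$} is a function $m\in[0,\infty]$ with $m(\zeta')\le e^{Ad_k(\zeta,\zeta')}m(\zeta)$. The rate is at most $16$ unless stated otherwise. A $k$-weight of rate $32$ is a $(k+1)$-weight of rate $1$. We write
\begin{align*}
\osc_k\Psi\le m\quad&\text{if }|\Psi(\zeta')-\Psi(\zeta)|\le m(\zeta)\,d_ke^{16d_k}\text{ for all }\zeta,\zeta',\text{ where }d_k=d_k(\zeta,\zeta'),\\
\Psi\prec_km\quad&\text{if }|\Psi|\le m\text{ and }\osc_k\Psi\le m.
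\end{align*}
For $d_k\ge c$ the oscillation bound follows, up to a constant, from $|\Psi|\le m$. Hence $\prec_k$ respects products, up to a constant, as long as the total rate is at most $16$.

\begin{lemm}\label{localize}
Let $\cC$ be a linear operator that annihilates constants. Suppose that $\Psi\prec_jm$ implies $|\cC\Psi|\le Am$ for all $j$-weights $m$ of rate $1$, where $A$ may depend on the state. If $i<j$ and $\osc_i\Psi\le m$ for an $i$-weight $m$ of rate $32$, then $|\cC\Psi|\le CA\lambda^{j-i}m$. The same holds with $\cC\Psi\prec_j\cdot$ in place of $|\cC\Psi|\le\cdot$.
\end{lemm}

\begin{proof}
For fixed $\zeta_0$ we have $\Psi-\Psi(\zeta_0)\prec_jC\lambda^{j-i}m(\zeta_0)e^{d_j(\zeta_0,\cdot)}$. Apply $\cC$ and evaluate at $\zeta_0$.
\end{proof}

\subsubsection*{Gaussian smoothing}
Let $\bD$ be a domain of level $k$, $\Phi\in\cX(\bD)$ and $\zeta=(t,\theta+\ii K*\phi)\in\bD$. Let $\tau\in[\tau_k,2^{14}\tau_k]$ and $s=t+\tau$. Fix a small constant $\eta$. Take $t'\in[t,t+\eta\tau]$ and $\nu$ supported in $[t,t+\eta\tau]$ with $\|\im\nu\|_k\le\eta$. Set
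\[
\tilde\phi=\phi\,1_{[t+\eta\tau,\infty)}+\int_t^{t+\eta\tau}\psi_r\,\phi(r)\dd r+\langle\im\nu,\psi_\cdot\rangle.
\]
Then $K*\tilde\phi=\im(\Theta+K*\nu)$ on $[s,\infty)$, and $|\tilde\phi|\le C\tau^{-1/2}$. The Cameron--Martin formula, continued analytically in the drift, gives
\begin{equation}\label{rep}
\begin{gathered}
U(t',\Theta+K*\nu):=P_{s-t'}\Phi(t',\Theta+K*\nu)=\bE[\cE\,\Phi(\zeta')],\\
\zeta'=\Big(s,\ \theta+K*\re\nu+\int_{t'}^sK(\cdot-w)\dd B_w+\ii K*(\tilde\phi1_{[s,\infty)})\Big),\\
\cE=\exp\Big(\ii\int_{t'}^s\tilde\phi\cdot a_0^{-1}\dd B+\frac12\int_{t'}^s\tilde\phi\cdot a_0^{-1}\tilde\phi\dd w\Big),\qquad|\cE|\le C.
\end{gathered}
\end{equation}
The essential point is that $\zeta'$ lies in the \emph{same} domain $\bD$. Indeed, for $w>s$,
\[
|\tilde\phi(w)-\phi(w)|\le C\sqrt\eta\,\tau(w-t)^{-3/2},\qquad(w-s)^{-1/2}-(w-t)^{-1/2}\ge\tfrac12\tau(w-t)^{-3/2}.
\]
So the passage of time frees more room than is used, if $\eta$ is small. In particular $P_\tau\Phi\in\cX(\bD)$. The curve of $\zeta'$ equals $\Theta+K*(\nu+1_{[t',s]}\dd B-\ii\tilde\phi1_{[t,s]})$, and therefore
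\begin{equation}\label{move}
d_k(\zeta,\zeta')\le\|\nu\|_k+C\Big(1+\tau^{-1/2}\sup_{[t,s]}|B-B_t|\Big).
\end{equation}

Translations need a larger domain. Let $(\bD,\bD^+)$ be $(\bD_k,\bD_{k+1})$ or $(\bD_{**},\bD_*)$, and let $\zeta\in\bD$ and $\Phi\in\cX(\bD^+)$. By Lemma \ref{spread}, $P_\tau\Phi(t,\Theta+y)$ is holomorphic in $\{y\in\bC^n:|y|<c\ell_k\}$. It is given by \eqref{rep} with $\theta+\re y$ and $\tilde\phi+\psi_*\im y$ in place of $\theta$ and $\tilde\phi$.

\begin{lemm}\label{smooth}
Let $|\Phi|\le m$ for a $k$-weight $m$ on a domain of level $k$. Let $\chi$ be supported in $[\tau_k,2^{13}\tau_k]$ with $\tau_k|\chi|+\tau_k^2|\chi'|\le1$. Then $\tau_k^{q/2}\int\chi(\tau)D^qP_\tau\Phi\dd\tau\prec_kCm$ for $q=0,2$. The bound on the absolute value needs only $\tau_k|\chi|\le1$.
\end{lemm}

\begin{proof}
By \eqref{rep} and \eqref{move}, $|U(t',\Theta+K*\nu)|\le Ce^{16\|\nu\|_k}m(\zeta)$. Cauchy's inequality bounds the derivatives of $U$ in directions $\nu_1,\dots,\nu_p$, $p\le3$, by the same quantity times $\prod\|\nu_i\|_k$. Since $\|\delta_t\|_k\le\tau_k^{-1/2}$, this proves the bound on the absolute value.

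Let $d=d_k(\zeta,\zeta')\le c$ and keep the final time $s$ fixed. Passing from $\zeta$ to $\zeta'$ changes four things.
\begin{itemize}
\item The factor $\chi(s-t)$ changes by at most $d/\tau_k$.
\item The curve changes by $K*\nu$ with $\|\nu\|_k\le2d$.
\item The direction of $D$ changes, and $\sqrt{\tau_k}\|\delta_{t'}-\delta_t\|_k\le d$.
\item The initial time changes, and $U(t,\cdot)=\bE U(t',\cdot+\int_t^{t'}K(\cdot-w)\dd B_w)$.
\end{itemize}
By the derivative bounds, each change contributes at most $Cd\,m(\zeta)$.
\end{proof}

Define the time averages
\[
\cA_k=\frac1{\tau_k}\int_{\tau_k}^{2\tau_k}P_\tau\dd\tau,\qquad\cB_k=\cA_k\cA_{k+1},\qquad\cB_{k,j}=\cB_k\cdots\cB_{j-1},\qquad\bar\cB_k=\cB_{k,\infty},
\]
where $\cB_{k,k}$ is the identity. For $k<j\le\infty$, $\cB_{k,j}$ averages $P_\tau$ against a probability density on $[\tau_k,3\tau_k]$. This density is bounded by $1/\tau_k$ and is $C\tau_k^{-2}$-Lipschitz. Hence the densities of $\cB_{k,j}$ and $\bar\cB_k$ differ by at most $C\tau_j/\tau_k^2$.

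Let $\chi_k$ be the distribution function of the density of $\cA_k$ minus that of $\cA_{k-1}\cB_{k-1}$. It is supported in $[\tau_k,5\tau_{k-1}]$, and $|\chi_k|+\tau_k|\chi_k'|\le2$. Put
\[
\cU_k=\int\chi_k(\tau)P_\tau\dd\tau,\qquad\cS_k=\frac12\int\chi_k(\tau)D^2P_\tau\dd\tau,\qquad\cT_k=\cS_k\bar\cB_k.
\]
By Lemma \ref{smooth}, $|\Phi|\le m$ implies $\cS_k\Phi\prec_kCm$. Also, $\cS_k$ annihilates constants.

\begin{lemm}\label{ito}
For admissible $M$ and $\Phi\in\cX(\bD_{**})$, the process
\[
\cU_k\Phi(\zeta_t)-\int_0^t\big(\cA_{k-1}\cB_{k-1}\Phi-\cA_k\Phi+\tilde h_r:\cS_k\Phi\big)(\zeta_r)\dd r
\]
is a martingale.
\end{lemm}

\begin{proof}
Fix $s$ and let $U$ be as in \eqref{rep}. Over a short step $[t,t']$, the quantities $U(t',\Theta_{t'})$ and $U(t,\Theta_t)$ are obtained from $U(t',\Theta_t+K*\nu)$ by taking $\nu=\dd M$, respectively by averaging over $\nu=\dd B$. Expand both to second order in $\nu$ and use the bounds in the previous proof. This gives
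\[
\bE[U(t',\Theta_{t'})-U(t,\Theta_t)\mid\cF_t]=\frac12\bE\Big[\int_t^{t'}\tilde h_r:D^2U(r,\Theta_r)\dd r\Bigm|\cF_t\Big]+O((t'-t)^{3/2}).
\]
Summing over fine partitions removes the error. Multiply by $\chi_k(s-t)$ and integrate in $s$.
\end{proof}

\subsubsection*{Carleson sequences}
For a real curve put $[\theta]_s=\|\phi\|_\infty$ if $\theta-\theta(s)=K*\phi$ on $[s,\infty)$, and $[\theta]_s=\infty$ if there is no such $\phi$. From $K^\sharp*K=1$ and the monotonicity of $K$,
\[
[\theta]_s\le\sup_{u>s}\frac{|\theta'(u)|}{K(u-s)},\qquad[\theta]_{s'}\le2[\theta]_s\quad(s'\ge s),\qquad|\theta(u)-\theta(s)|\le[\theta]_s\int_0^{u-s}K.
\]
For a state $\zeta$ with real part $(t,\theta)$, define its slope and position at scale $k$ by
\[
V_k(\zeta)=\sqrt{\tau_k}\sup_{s\ge t+\tau_k}[\theta]_s,\qquad x_k(\zeta)=\theta(t+\tau_k),\qquad z_k(\zeta)=(t,x_k(\zeta)).
\]
The bounds on the derivatives of $K$ give, with $d_k=d_k(\zeta,\zeta')$,
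\begin{equation}\label{Vmove}
V_k(\zeta')\le V_k(\zeta)+Cd_k,\qquad|x_k(\zeta')-x_k(\zeta)|\le C\ell_k(1+V_k(\zeta))(1+d_k).
\end{equation}
Hence $w_k=e^{c_1V_k}$ is a $k$-weight of rate $\frac12$ for a small constant $c_1$. For the forward curve of a path $M$, extended by zero to negative times, we have $\Theta_t'(u)=\int_{-\infty}^tK''(u-w)(M_w-M_t)\dd w$. Consequently
\begin{equation}\label{Vpath}
V_k(t,\Theta_t)\le C\sum_{i\le k}\lambda^{k-i}\,\tau_i^{-1/2}\sup_{t-\tau_i\le w\le t}|M_t-M_w|.
\end{equation}

Let $\kappa_k$ be the probability density on $\bR^{1+n}$ proportional to $(1+|t|/\tau_k)^{-2}(1+|y|/\ell_k)^{-n-1}$. Then $\kappa_k*\kappa_j\le C\kappa_k$ for $j\ge k$. For $\mu\ge0$ the function $\kappa_k*\mu$ varies slowly: a shift by $(t,y)$ changes it by at most the factor $(1+|t|/\tau_k)^2(1+|y|/\ell_k)^{n+1}$.

Fix a cutoff $N$; no constant will depend on it. For nonnegative functions $\mu=(\mu_j)_{0\le j\le N}$ on $\bR^{1+n}$ define the \emph{Carleson norm}
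\[
\|\mu\|=\sup_{l\ge0}\ \Big\|\sum_{j\ge l}\kappa_l*\mu_j\Big\|_\infty.
\]
For fixed $\varrho<1$, the sequences $(\kappa_j*\mu_j)_j$ and $(\sum_{j\ge k}\varrho^{j-k}\mu_j)_k$ have norm at most $C\|\mu\|$. For a single function $\mu$ define the $k$-weight of rate $1$
\[
\fb_k[\mu](\zeta)=\sup_{\zeta'\text{ real}}e^{-d_k(\re\zeta,\zeta')}\,w_k(\zeta')\,(\kappa_k*\mu)^{1/2}(z_k(\zeta')).
\]
By \eqref{Vmove},
\begin{equation}\label{hull}
w_k\,(\kappa_k*\mu)^{1/2}(z_k)\le\fb_k[\mu]\le Cw_k^2\,(\kappa_k*\mu)^{1/2}(z_k).
\end{equation}

\begin{lemm}\label{average}
Let $\cP=\int\chi(\tau)P_\tau\dd\tau$, where $\chi$ is supported in $[\tau_k,3\tau_k]$ and $|\chi|\le1/\tau_k$. Let $j>k$ and $p\in\{1,2\}$.
\begin{itemize}
\item[(i)] If $|\Phi|\le m\,\fb_j[\mu]^p$ on a domain of level $k$, with $m$ a $k$-weight, then $|\cP\Phi|\le Cm\,w_k(\kappa_k*\mu)^{p/2}(z_k)$.
\item[(ii)] If this hypothesis holds on $\bD^+$ with $m=1$, then $\ell_k^q\nabla^q\cP\Phi$, $q\le2$, obeys the same bound on $\bD$. If instead $|\Phi|\le\fb_i[\mu]$ on $\bD^+$ with $i\le k$, then $|\ell_k\nabla\cP\Phi|\le C\fb_i[\mu]$ on $\bD$.
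\end{itemize}
Sums of such majorants may be treated term by term.
\end{lemm}

\begin{proof}
Use \eqref{rep} with $t'=t$ and $\nu=0$. The value $\mathsf X$ of the curve of $\zeta'$ at time $s$ is Gaussian, with mean $\theta(s)$ and covariance comparable to $\ell_k^2I$. Let $\xi$ denote a measurable seminorm of $B$ with $\bE\xi\le C$, which may change from line to line. By \eqref{move} and \eqref{Vpath},
\[
V_j(\zeta')\le\lambda V_k(\zeta)+\xi,\qquad|x_j(\zeta')-\mathsf X|\le C\ell_j(V_k(\zeta)+\xi),\qquad m(\zeta')\le Ce^{C\xi}m(\zeta).
\]
By \eqref{hull} and slow variation,
\[
|\Phi(\zeta')|\le Cm(\zeta)\,w_k(\zeta)^{1/4}e^{C\xi}(\kappa_j*\mu)^{p/2}(s,\mathsf X).
\]
Regressing $B$ on $\mathsf X$ gives $\xi\le\xi'+C|\mathsf X-\theta(s)|/\ell_k$, where $\xi'$ is independent of $\mathsf X$ and has Gaussian tails. Hence, for $f\ge0$,
\begin{equation}\label{regress}
\bE[e^{C\xi}f(\mathsf X)]\le C\int f(y)\,\ell_k^{-n}e^{-|y-\theta(s)|/\ell_k}\dd y.
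\end{equation}
Now integrate in $\tau$. Use $|\theta(s)-x_k|\le C\ell_kV_k$, Jensen's inequality and $\kappa_k*\kappa_j\le C\kappa_k$. This proves (i). For (ii), apply the same argument to complex translations of size $c\ell_k$ and use Cauchy's inequality. A real translation of size $C\ell_i$ changes $\fb_i[\mu]$ by a bounded factor.
\end{proof}

Let $\varphi_k$ be the centred Gaussian density on $\bR^n$ with covariance $c\ell_k^2I$, with $c$ small. For a function $f(t,y)$ put $\Delta_kf=|\ell_k\nabla\varphi_k*f|^2$, the convolution being in $y$.

\begin{lemm}\label{point}
Let $f(t,y)$ be bounded and Borel, and let $\cP$ be as in Lemma \ref{average}.
\begin{itemize}
\item[(i)] On $\bD_k$ we have $|\cP f|+|\ell_k\nabla\cP f|\le Cw_k(\kappa_k*|f|)(z_k)$ and $|\ell_k\nabla\cP f|\le C\fb_k[\Delta_kf]$. Moreover $\cT_kf=\ell_k\nabla\cdot J$, with $J\prec_kC\fb_k[\Delta_kf]$ and $\cT_kf\prec_kC\fb_k[\Delta_kf]$.
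\item[(ii)] $\|(\Delta_jf)_{j\ge k}\|^{1/2}\le C\min\{\|f\|_\infty,\ell_k\|\nabla f\|_\infty\}$.
\item[(iii)] If $|f_j|+\ell_j|\nabla f_j|\le\kappa_j*\mu_j$ for all $j$, then $(\Delta_k\sum_{j>k}f_j)_k$ and $(\Delta_k\sum_jf_j)_k$ have Carleson norm at most $C\|\mu\|^2$.
\end{itemize}
\end{lemm}

\begin{proof}
(i) We have $P_\tau f(\zeta)=(p*f(s,\cdot))(\Theta(s))$ for a Gaussian density $p$, so $DP_\tau f=K(\tau)\nabla P_\tau f$. Factor $p=\tilde p*\varphi_k$, where $\tilde p$ is Gaussian with covariance comparable to $\ell_k^2I$. Note that $|\im\Theta(s)|\le C\ell_k$ and $|\theta(s)-x_k|\le C\ell_kV_k$. Thus each $\ell_k^q\nabla^q\tilde p(\Theta(s)-y)$ is at most $C_q(1+V_k)^{n+1}$ times the spatial factor of $\kappa_k$ at $x_k-y$. This gives the bounds on absolute values.

With a Lipschitz $\tilde\chi$ we can write $\cT_kf=\frac12\int\tilde\chi(\tau)K(\tau)^2\nabla^2P_\tau f\dd\tau$. Define $J$ by dropping one derivative and dividing by $\ell_k$. A move of length $d\le c$ changes $\Theta(s)$ by at most $C\ell_kd$, the covariance by at most $C\ell_k^2d$, and $\tilde\chi K^2$ by at most $CK(\tau_k)^2d$. This gives the oscillation bounds.

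(ii) We have the weighted Plancherel inequality
\begin{equation}\label{planch}
\sum_{j\ge l}\kappa_l*\Delta_jf\le C\kappa_l*|f|^2.
\end{equation}
To see it, fix the time and a cube of side $\ell_l$. Apply Plancherel's theorem to the part of $f$ on the tripled cube, and use Gaussian decay for the rest. Then sum over cubes. Together with $\Delta_jf\le C\ell_j^2\|\nabla f\|_\infty^2$, this gives (ii).

(iii) Put $\bar\mu_j=\kappa_j*\mu_j$ and $F=\kappa_l(z-\cdot)\bar\mu_j$, with $j\ge l$. Slow variation gives $F\le C\kappa_j*F$, so $\int F\sum_{i\ge j}\bar\mu_i\le C\|\mu\|\int F$. Summing over $j\ge l$ yields $\kappa_l*(\sum_{j\ge l}\bar\mu_j)^2\le C\|\mu\|^2$. So \eqref{planch} handles $\sum_{j\ge l}f_j$. For $k\ge l$, each of the two sums in (iii) differs from this one only by terms with $j\le k$. For these, $(\Delta_kf_j)^{1/2}\le C\rho^{k-j}\bar\mu_j$ and $\bar\mu_j\le\|\mu\|$.
\end{proof}

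The last preliminary says that, seen from a coarser scale, a functional behaves like a function of $(t,\Theta(t))$. It is proved in the Appendix.

\begin{lemm}\label{decouple}
Let $r\in\cX(\bD_j)$ with $|r|\le\fb_j[\mu]^2$. There is a bounded function $\hat r(t,y)$ with $|\hat r|+\ell_j|\nabla\hat r|\le C\kappa_j*\mu$ such that, for every $k<j$ and $\cP$ as in Lemma \ref{average},
\[
|\cP(r-\hat r)|+|\ell_k\nabla\cP(r-\hat r)|\le C\rho^{j-k}w_k(\kappa_k*\mu)(z_k)\qquad\text{on }\bD_k.
\]
\end{lemm}

\subsection{Key estimates for the effective operators}

Let $h(t,y)$ be a matrix-valued Borel function with $|h|\le\ep$, smooth in $y$ with bounded derivatives. Define operators on matrix-valued functionals, downwards from $k=N$, by
\begin{equation}\label{RG}
\cH_N\Psi=(\bar\cB_Nh):\Psi,\qquad\cI_k=\sum_{p\ge0}(\cS_k\cH_k)^p,\qquad\cR_k=\cH_k\cI_k,\qquad\cH_{k-1}=\cB_{k-1}\cR_k.
\end{equation}
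Put $\cL_k=\cI_k-\mathrm{Id}$. One should think of $\cH_k$ as multiplication by $h$, seen from scale $k$. For an operator $\cC$, let $\cC\one$ denote its action on constant matrices, and put $\cC^\circ\Psi=\cC\Psi-(\cC\one)\Psi$. Write $g_k=\cH_k\one$.

Translating $h$ in $y$ changes these operators smoothly, so the functionals below have bounded translation derivatives, with bounds that may depend on $N$ and $h$. We also use \emph{shear covariance}: adding a fixed real continuous curve $\theta_0$ to all states amounts to replacing $h(t,y)$ by $h(t,y+\theta_0(t))$. It preserves $d_k$, $\|h\|_\infty$ and $\|\nabla h\|_\infty$.

\begin{prop}\label{effective}
The operators \eqref{RG} are well defined. There is a sequence $\mu$ with $\|\mu\|\le C\ep^2$ such that, with $\fb_k=\fb_k[\mu_k]$, the following hold on every domain of level $k$, for $1\le k\le N$.
\begin{itemize}
\item[(i)] If $\Psi\prec_km$ for a $k$-weight $m$ of rate $8$, then $|\cH_k\Psi|\le C\ep m$ and $\cL_k\Psi\prec_kC\ep m$. Moreover $\ell_k[\nabla,\cL_k]\Psi\prec_k\fb_km$ and $\ell_k[\nabla,\cL_k]\Psi\prec_kC\ep m$.
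\item[(ii)] $\cL_k\one=\ell_k\nabla\cdot J^1_k+r^1_k$, where $\cL_k\one,\ J^1_k,\ \ell_k\nabla\cdot J^1_k\prec_k\fb_k$ and $r^1_k\prec_k\fb_k^2$.
\item[(iii)] $\cL_k\one\prec_kC\rho^k\ell_0\|\nabla h\|_\infty$.
\end{itemize}
\end{prop}

\begin{proof}
Say that a family indexed by $j$ has \emph{square size} at most $A$ if it is dominated by $\fb_j[\mu_j]$ for some $\mu$ with $\|\mu\|\le A^2$. Say that it has \emph{linear size} at most $A$ if it is dominated by $\fb_j[\mu_j]^2$ for some $\mu$ with $\|\mu\|\le A$. Put $\delta_k=\min\{\ep,\rho^k\ell_0\|\nabla h\|_\infty\}$.

We argue by downward induction on $k$, simultaneously for all $h$. Along the way we construct decompositions on $\bD_j$,
\begin{equation}\label{dec}
\cS_jg_j=\ell_j\nabla\cdot J^0_j+r^0_j.
\end{equation}
For the indices $j>k$, introduce the following quantities.
\begin{itemize}
\item $\mathsf H$ is the best constant, over all $h$ and all domains of level $j$, such that $\Psi\prec_jm$ implies $|\cH_j\Psi|\le\mathsf Hm$.
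\item $\mathsf A$ is the square size of $|\ell_j\nabla g_j|$ and, in the sense of $\prec_j$, of $J^0_j$, $\ell_j\nabla\cdot J^0_j$ and $\cS_jg_j$.
\item $\mathsf B$ is the square size of $\ell_j[\nabla,\cH_j]$, in the sense that $\Psi\prec_jm$ implies $|\ell_j[\nabla,\cH_j]\Psi|\le\fb_j[\mu_j]m$.
\item $\mathsf R$ is the linear size of $r^0_j$ in the sense of $\prec_j$.
\end{itemize}
Primes denote the same quantities for the indices $j\ge k$. At the start, $k=N$, the unprimed quantities vanish.

Assume that $\mathsf H$ is small. By Lemma \ref{smooth}, the series for $\cI_j$ converges for $j>k$. The operators $\cL_j$ and $\cR_j$ have norm at most $C\mathsf H$, and $\cH_j\cL_j$ has norm at most $C\mathsf H^2$. Since $[\nabla,\cI_j]=\cI_j\cS_j[\nabla,\cH_j]\cI_j$, the commutators of $\ell_j\nabla$ with $\cI_j$ and $\cR_j$ have square size at most $C\mathsf B$, for weights of rate $15$. The commutator with $\cH_j\cL_j$ has square size at most $C\mathsf H\mathsf B$.

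\emph{Step 1: the effective coefficient.} Put $q_j=\cH_j\cL_j\one=\cR_j\cS_jg_j$. By \eqref{dec},
\[
q_j=\ell_j\nabla\cdot\tilde J_j+\tilde r_j,\qquad\tilde J_j=\cR_jJ^0_j,\qquad\tilde r_j=\cR_jr^0_j-\ell_j[\nabla,\cR_j]\cdot J^0_j.
\]
Here $(\tilde J_j)$ has square size at most $C\mathsf H\mathsf A$. The family $(\tilde r_j)$ has linear size at most $C\mathsf Q$, where $\mathsf Q=\mathsf H\mathsf R+\mathsf A\mathsf B$. Let $\hat r_j$ be obtained from $\tilde r_j$ by Lemma \ref{decouple}.

For $l\ge k$, iterating \eqref{RG} gives $g_l=\bar\cB_lh+\sum_{j>l}\cB_{l,j}q_j$. Thus
\begin{gather*}
g_l=\bar\cB_l\hat h_l+\ell_l\nabla\cdot\mathsf J_l+\mathsf r_l,\qquad\hat h_l=h+\sum_{j>l}\hat r_j,\\
\mathsf J_l=\sum_{j>l}\frac{\ell_j}{\ell_l}\cB_{l,j}\tilde J_j,\qquad\mathsf r_l=\sum_{j>l}\big[\cB_{l,j}(\tilde r_j-\hat r_j)+(\cB_{l,j}-\bar\cB_l)\hat r_j\big].
\end{gather*}
We estimate the three parts on $\bD_l$.
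\begin{itemize}
\item By Lemma \ref{point}(ii) and (iii), $\|(\Delta_l\hat h_l)_{l\ge k}\|^{1/2}\le C(\delta_k+\mathsf Q)$. Also $\kappa_l*|\hat h_l|\le C(\ep+\mathsf Q)$.
\item By Lemma \ref{average} and \eqref{gain}, $\ell_l^q\nabla^q\mathsf J_l$ has square size at most $C\mathsf H\mathsf A$ for $q\le2$.
\item By Lemmas \ref{decouple} and \ref{point}(i), $|\mathsf r_l|+|\ell_l\nabla\mathsf r_l|\le w_l(\kappa_l*\mu'_l)(z_l)$ with $\|\mu'\|\le C\mathsf Q$. Since $\kappa_l*\mu_l'\le\|\mu'\|$, both the linear size and the square size are at most $C\mathsf Q$.
\end{itemize}
Apply $\cS_l$. Define $J^0_l$ as $\cS_l\mathsf J_l$ plus the field that Lemma \ref{point}(i) associates with $\cT_l\hat h_l$, and put $r^0_l=\cS_l\mathsf r_l$. Then \eqref{dec} holds, and
\begin{equation}\label{ind1}
\mathsf A'\le C(\delta_k+\mathsf H\mathsf A+\mathsf Q),\qquad\mathsf R'\le C\mathsf Q.
\end{equation}
At a state with zero real part we have $w_l=1$, so there $|g_l|\le C(\ep+\mathsf H\mathsf A+\mathsf Q)$. The induction covers all $h$, so shear covariance extends this to every state:
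\begin{equation}\label{ind2}
\mathsf G:=\max_{l\ge k}\sup_{\bD_l}|g_l|\le C\sup_h(\ep+\mathsf H\mathsf A+\mathsf Q).
\end{equation}

\emph{Step 2: the operator.} Put $\cC_j=\big(\cB_j(g_{j+1}+\cH_{j+1}\cL_{j+1})\big)^\circ$, where $g_{j+1}$ acts by multiplication. Then $\cH_j^\circ=\cB_j\cH_{j+1}^\circ+\cC_j$ and $\cH_N^\circ=0$. Therefore
\[
\cH_l=g_l+\sum_{j=l}^{N-1}\cB_{l,j}\cC_j,\qquad[\nabla,\cH_l]=\nabla g_l+\sum_{j=l}^{N-1}\cB_{l,j}[\nabla,\cC_j].
\]
Let $\Psi\prec_lm$. Both $\cC_j$ and $[\nabla,\cC_j]$ annihilate constants. Hence Lemma \ref{localize} gives $|\cC_j\Psi|\le C(\mathsf G+\mathsf H^2)\lambda^{j-l}m$; for $j=l$ this is immediate.

For the commutator, Lemma \ref{average}(i) applies to $\cB_j$ acting on $\nabla g_{j+1}$ and $[\nabla,\cH_{j+1}\cL_{j+1}]$. Together with Lemma \ref{localize} it gives
\[
|\ell_j[\nabla,\cC_j]\Psi|\le\lambda^{j-l}m\,\fb_j[\mu''_j],\qquad\|\mu''\|^{1/2}\le C(\mathsf A'+\mathsf H\mathsf B).
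\]
Apply Lemma \ref{smooth} to the first bound and Lemma \ref{average}(i) to the second. The sums over $j$ converge geometrically, because $\lambda^{j-l}\ell_l/\ell_j\le C\rho^{j-l}$. Thus
\begin{equation}\label{ind3}
\mathsf H'\le C(\mathsf G+\mathsf H^2),\qquad\mathsf B'\le C(\mathsf A'+\mathsf H\mathsf B).
\end{equation}

\emph{Step 3: conclusion.} Choose $C_1$, then $C_2$, then $C_3$ large, and finally $\ep$ small. By \eqref{ind1}--\eqref{ind3}, the bounds
\[
\mathsf H\le C_1\ep,\qquad\mathsf A+\mathsf B\le C_2\delta_k,\qquad\mathsf R\le C_3\delta_k^2
\]
pass to the primed quantities. Since $\delta_k\le\delta_{k-1}$, the induction closes.

At states with zero real part, a family of square size $C\delta_k$ is bounded by $C\delta_k$. Shear covariance therefore gives (iii), as $\cL_k\one=\cI_k\cS_kg_k$. It also gives the uniform commutator bound in (i). For (ii) take $J^1_k=\cI_kJ^0_k$ and $r^1_k=\cI_kr^0_k-\ell_k[\nabla,\cI_k]\cdot J^0_k$. The bound on $\ell_k\nabla\cdot J_k^1$ uses the uniform commutator bound.
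\end{proof}

\subsection{Key estimates along an arbitrary martingale}

In this subsection $M$ is admissible, and $\tilde h$ need not be related to $h$. All conclusions concern $t\le1$, so we may continue $M$ with $\tilde h_t=0$ for $t\ge1$. Functionals are evaluated along $\zeta_t$, and $\|\cdot\|_2$ is the norm of $L^2(\dd t\otimes\bP)$. Put $\bar\rho=\rho^{1/4}$. For a Carleson sequence $\mu$ set
\[
\fb_j^*[\mu]=\sum_{i=0}^j\bar\rho^{\,j-i}\fb_i[\mu_i],\qquad\mathsf n_j[\mu]=\|1_{[0,2]}\fb_j^*[\mu]\|_2+\sqrt{\tau_j}\,\|\mu\|^{1/2}.
\]
Each $\fb_j^*$ is a $j$-weight of rate $1$. By \eqref{Vpath} and \eqref{hull}, $\bE\,\fb_j^*(\zeta_t)^2\le C\|\mu\|$ for $t\le2$. Hence, if $\Psi\prec_j\fb_j^*$, the process $\Psi_j=1_{[0,2]}(t)\Psi(\zeta_t)$ satisfies
\begin{equation}\label{holder}
\|\Psi_j\|_2\le C\mathsf n_j,\qquad\|\Psi_j(\cdot+s)-\Psi_j\|_2\le C\mathsf n_j\sqrt{s/\tau_j}\qquad(s>0).
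\end{equation}

A \emph{chain} is a sequence $(\Upsilon_j)_{0\le j\le N}$ of adapted processes, $C^1$ in time and vanishing outside $[0,2]$, with $\Upsilon_0=0$. Its norm is
\[
\|\Upsilon\|=\sup_j\big(\|\Upsilon_j\|_\infty+\tau_j\|\dot\Upsilon_j\|_\infty\big)+\Big(\sum_j\|\Upsilon_j-\Upsilon_{j-1}\|_2^2+\tau_j^2\|\dot\Upsilon_j\|_2^2\Big)^{1/2}.
\]
Products of chains satisfy $\|\Upsilon\Upsilon'\|\le C\|\Upsilon\|\|\Upsilon'\|$.

Let $\Pi_j$ be convolution in time with $\tau_j^{-1}\pi(\cdot/\tau_j)$, where $\pi$ is a smooth probability density on $[0,1]$. Let $\mathsf y$ be bounded, adapted and zero outside $[0,1]$. By Plancherel's theorem in time, $(\Pi_j\mathsf y)_{j\ge1}$ is a chain of norm at most $C\|\mathsf y\|_\infty$. Moreover, whenever \eqref{holder} holds,
\begin{equation}\label{pair}
\sum_j\Big|\bE\int(\mathsf y-\Pi_j\mathsf y)\Psi_j\dd t\Big|\le C\|\mathsf y\|_\infty\Big(\sum_j\mathsf n_j^2\Big)^{1/2}.
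\end{equation}
Indeed, let $\mathsf y^{(l)}$ be the part of $\mathsf y$ with frequencies of modulus in $[\tau_l^{-1},\tau_{l+1}^{-1})$. It contributes at most $C\lambda^{|j-l|}\|\mathsf y^{(l)}\|_2\,\mathsf n_j$ to the $j$th term.

\begin{lemm}\label{cancel}
\begin{itemize}
\item[(i)] $\sum_j\mathsf n_j[\mu]^2\le C\|\mu\|$.
\item[(ii)] For $1\le j\le N$ let $J_j\prec_j\fb_j^*[\mu]$ on $\bD_*$, and let $f_j=\ell_j\nabla\cdot J_j\prec_j\fb_j^*[\mu]$ on $\bD_{**}$. Then every chain satisfies
\[
\Big|\sum_j\bE\int\Upsilon_jf_j\dd t\Big|\le C\|\Upsilon\|\,\|\mu\|^{1/2}.
\]
\end{itemize}
\end{lemm}

\begin{proof}
Let $\cK\ge1$ be the least constant such that $\sum_j\bE\int_0^3(\kappa_j*\mu_j)(t,Y_t)\dd t\le\cK\|\mu\|$ for all $\mu$. It is finite because $N$ is. We first prove both claims with a factor depending on $\cK$, and then bound $\cK$.

\emph{Step 1: $\sum_j\mathsf n_j^2\le C\cK\|\mu\|$.} Fix $l$ and $t\le2$. Put $t_i=(t-2\tau_i)_+$ and $\xi_i=\tau_i^{-1/2}\sup_{[t_i,t]}|M-M_t|$. By \eqref{Vpath}, considering the index that maximizes $2^{i-l}\xi_i$,
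\[
w_l(\zeta_t)^4\le C+C\sum_{i=0}^le^{C\xi_i}1_{\{\xi_i>2^{l-i}\}}.
\]
Given $\cF_{t_i}$, the variable $\xi_i$ has Gaussian tails. Also $\kappa_l\le C^{l-i}\kappa_i$, and $x_l(\zeta_t)$ is within $C^{l-i+1}\xi_i\ell_i$ of $y_i=\Theta_{t_i}(t+\tau_l)$. Hence
\[
\bE\big[e^{C\xi_i}1_{\{\xi_i>2^{l-i}\}}(\kappa_l*\mu_l)(z_l)\bigm|\cF_{t_i}\big]\le C\rho^{l-i}(\kappa_i*\mu_l)(t,y_i).
\]
Conditionally on $\cF_{t_i}$, $Y_{t+\tau_l}$ is within $C\ell_i$ of $y_i$ with probability at least $\frac12$. By slow variation we may therefore replace $(t,y_i)$ by $(t+\tau_l,Y_{t+\tau_l})$ under the expectation. The constant term is handled in the same way, conditioning on $\cF_t$. With \eqref{hull} we obtain
\[
\bE\int_0^2\fb_l[\mu_l]^2\dd t\le C\sum_{i=0}^l\rho^{l-i}\,\bE\int_0^3(\kappa_i*\mu_l)(t,Y_t)\dd t.
\]
Summing over $l$ proves the claim.

\emph{Step 2: (ii) holds with constant $C\cK^{1/2}$.} Let $\cK'$ be the best constant in (ii), which is finite. Put $\bar\cA_l=\cA_l\bar\cB_l$, so that $\bar\cA_{l-1}=\cA_{l-1}\cB_{l-1}\bar\cB_l$. Apply Lemma \ref{ito} to $\Phi=\bar\cB_lf_j$, integrate by parts against $\Upsilon_{l\wedge j}$, and sum over $l$. This gives
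\begin{equation}\label{tele}
\begin{split}
\bE\int\Upsilon_jf_j={}&\bE\int\Upsilon_j(f_j-\bar\cA_Nf_j)+\sum_{l=1}^j\bE\int(\Upsilon_l-\Upsilon_{l-1})\bar\cA_{l-1}f_j\\
&+\sum_{l=1}^N\bE\int\dot\Upsilon_{l\wedge j}\,\cU_l\bar\cB_lf_j+\sum_{l=1}^N\bE\int\Upsilon_{l\wedge j}\,\tilde h:\cT_lf_j.
\end{split}
\end{equation}
Let $\mu'_l=\sum_{i\ge l}\bar\rho^{\,i-l}\mu_i$, so that $\|\mu'\|\le C\|\mu\|$. For $j\ge l$ we have $\bar\cB_lf_j=\ell_j\nabla\cdot\bar\cB_lJ_j$. Lemmas \ref{smooth} and \ref{average} and \eqref{gain} give
\begin{equation}\label{coarse}
\sum_{j\ge l}\frac{\ell_j}{\ell_l}|\bar\cB_lJ_j|\le C\fb_l^*[\mu']\ \text{ on }\bD_*,\qquad\sum_{j\ge l}|\bar\cB_lf_j|\le C\fb_l^*[\mu']\ \text{ on }\bD_{**}.
\end{equation}
For $j<l$, Lemma \ref{localize} gives
\begin{equation}\label{fine}
\cT_lJ_j,\ \cT_lf_j\prec_lC\lambda^{l-j}\fb_j^*[\mu].
\end{equation}
Likewise $|f_j-\bar\cA_Nf_j|\le C\lambda^{N-j}\fb_j^*[\mu]$, and $|\cU_l\bar\cB_lf_j|\le C\tau_l\fb_j^*[\mu]$ for $l>j$.

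Sum \eqref{tele} over $j$. By these bounds, the Cauchy--Schwarz inequality and Step 1, the first three terms contribute $O(\mathsf E)$, where $\mathsf E=\|\Upsilon\|(\cK\|\mu\|)^{1/2}$. By \eqref{fine}, replacing $\Upsilon_{l\wedge j}$ by $\Upsilon_l$ in the last term also costs $O(\mathsf E)$. What remains is $\sum_l\bE\int\Upsilon_l\,\tilde h:f_l'$, where
\[
f'_l=\sum_j\cT_lf_j=\ell_l\nabla\cdot J'_l,\qquad J'_l=\sum_j\frac{\ell_j}{\ell_l}\cT_lJ_j.
\]
By \eqref{coarse}, \eqref{fine} and \eqref{gain}, $(J_l')$ satisfies the hypothesis of (ii) with $C\mu'$. By \eqref{pair} we may replace $\tilde h$ by $\Pi_l\tilde h$ at a cost $O(\mathsf E)$. The chain $(\Upsilon_l\Pi_l\tilde h)$ has norm at most $C\ep\|\Upsilon\|$. Hence $\cK'\le C\cK^{1/2}+C\ep\cK'$, and the claim follows.

\emph{Step 3: $\cK\le C$.} Let $\|\mu\|=1$ and $f=1_{[0,3]}(t)\sum_j\kappa_j*\mu_j$. Then $f\le N+1$, and $f$ varies slowly in $y$ at scale $\ell_N$. So $\bE[f(t+\tau,Y_{t+\tau})\mid\cF_t]\le CP_\tau f(\zeta_t)$ for $\tau\le5\tau_N$, and
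\[
\bE\int_0^3f(t,Y_t)\dd t\le C+C\,\bE\int_0^\infty\bar\cA_Nf\dd t.
\]
By Lemma \ref{ito}, the last integral equals
\[
\bE\int_0^3\bar\cA_0f\dd t+\sum_{l=1}^N\cU_l\bar\cB_lf(\zeta_0)+\sum_{l=1}^N\bE\int\tilde h:\cT_lf\dd t.
\]
We have $\kappa_l*f\le C(l+1)$. So by Lemma \ref{point}(i) the first two terms are at most $C+C\sum_l\tau_l(l+1)\le C$. By Lemma \ref{point}(i) and (iii), the functionals $\cT_lf$ satisfy the hypothesis of (ii) with a sequence of norm at most $C$. By \eqref{pair} and Step 2, the last term is at most $C\ep\cK^{1/2}$. Thus $\cK\le C+C\cK^{1/2}$.
\end{proof}

We use the John--Nirenberg inequality in the following form \cite[Proposition 2.2 and Theorem 2.3]{Le}. Let $(U_r)_{r\le R}$ be a c\`adl\`ag process adapted to $(\cG_r)$, whose jumps are bounded by $\delta$ and which satisfies $\bE[|U_R-U_r|\mid\cG_r]\le\delta$ for all $r$. Then $\bE\exp(c|U_R-U_0|/\delta)\le2$ for a universal $c>0$.

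\begin{prop}\label{hessian}
Let $\Gamma_0\in\cX(\bD_*)$ be real at real states, with $\Gamma_0\prec_0\ep$. Put $\Gamma_k=\cI_k\Gamma_{k-1}$ for $1\le k\le N$. Then every admissible $M$ satisfies
\[
\bE\int_0^1|\Gamma_N(\zeta_t)|^2\dd t\le C.
\]
Moreover $\osc_N\Gamma_N\le\eta_N(1+|\Gamma_N|)$, where $\eta_N\to0$ as $N\to\infty$ for fixed $h$.
\end{prop}

\begin{proof}
Put $G_j=1+|\Gamma_j|$. In Steps 1--3 we use only that $\osc_0\Gamma_0\le C_*\ep G_0$, for a constant $C_*$ fixed in Step 1.

\emph{Step 1: a Harnack inequality.} We claim that
\begin{equation}\label{harnack}
\osc_j\Gamma_j\le C_*\ep G_j,\qquad|\Gamma_j-\Gamma_{j-1}|\le C\ep G_{j-1}.
\end{equation}
Suppose the first bound holds for $j-1$. Then $G_{j-1}$ is a $(j-1)$-weight of rate $17$, hence a $j$-weight of rate $1$, and $\Gamma_{j-1}\prec_jG_{j-1}$. Proposition \ref{effective}(i) gives $\Gamma_j-\Gamma_{j-1}=\cL_j\Gamma_{j-1}\prec_jC\ep G_{j-1}$. So $\osc_j\Gamma_j\le(\lambda C_*+C)\ep G_{j-1}$. This proves \eqref{harnack} for large $C_*$ and small $\ep$.

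Suppose now that $\cL_j\one\prec_j\mathfrak c_j$ for $j$-weights $\mathfrak c_j$ of rate $1$. Write
\[
\Gamma_j-\Gamma_{j-1}=(\cL_j\one)\Gamma_{j-1}+\cL_j^\circ\Gamma_{j-1}.
\]
Lemma \ref{localize} and induction give $\Gamma_j-\Gamma_{j-1}\prec_jo_j$ and $\osc_j\Gamma_j\le o_j$, where $o_0=C_*\ep G_0$ and $o_j=2\lambda o_{j-1}+C\mathfrak c_jG_{j-1}$. Thus, with $\mathfrak c_0=\ep$,
\[
o_j\le CG_j\sum_{l\le j}\rho^{j-l}\mathfrak c_l.
\]
Taking $\mathfrak c_j$ from Proposition \ref{effective}(iii) proves the last assertion of the proposition. From now on take $\mathfrak c_j=\fb_j$, and put $\mu_0\equiv\ep^2$. Then $o_j\le C\fb_j^*G_j$, and $\sum\mathsf n_j^2\le C\ep^2$ by Lemma \ref{cancel}(i).

\emph{Step 2: linearization.} Define tensors, independent of $\Gamma$, by $L_j=\cL_j\one+\sum_{1\le i<j}\cL_j^\circ L_i$. Then $L_j=\ell_j\nabla\cdot J_j+r_j$, where
\[
J_j=J^1_j+\sum_{i<j}\frac{\ell_i}{\ell_j}\cL^\circ_jJ_i,\qquad r_j=r^1_j+\sum_{i<j}\big(\cL^\circ_jr_i-\ell_i[\nabla,\cL^\circ_j]\cdot J_i\big).
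\]
On functionals controlled at scale $i<j$, Lemma \ref{localize} and Proposition \ref{effective}(i) bound $\cL_j^\circ$ by $C\ep\lambda^{j-i}$. They bound $\ell_i[\nabla,\cL_j^\circ]$ both by $C\ep\rho^{j-i}$ and by $C\fb_j\rho^{j-i}$. Since $\fb_i^*\le\bar\rho^{\,i-j}\fb_j^*$, induction yields
\begin{equation}\label{lin}
L_j,\ J_j,\ \ell_j\nabla\cdot J_j\prec_jC\fb_j^*,\qquad r_j\prec_jC(\fb_j^*)^2.
\end{equation}
We claim that
\begin{equation}\label{err}
e_j:=\Gamma_j-\Gamma_{j-1}-L_j\Gamma_{j-1}\prec_jC(\fb_j^*)^2G_{j-1}.
\end{equation}
Substituting $\Gamma_{j-1}=\Gamma_0+\sum_{i<j}(L_i\Gamma_{i-1}+e_i)$ into $\cL_j^\circ\Gamma_{j-1}$ gives, for any constant $E$,
\[
e_j=\cL_j^\circ\Gamma_0+\sum_{i<j}\cL_j^\circ e_i+\sum_{i<j}\Big[\cL_j^\circ\big(L_i(\Gamma_{i-1}-E)\big)-(\cL_j^\circ L_i)(\Gamma_{j-1}-E)\Big].
\]
The first term is controlled by $C\ep\lambda^jo_0\le C(\fb_j^*)^2G_{j-1}$. The second is absorbed by induction, thanks to the factor $\ep\lambda^{j-i}$. To estimate the bracket at a state $\zeta_0$, take $E=\Gamma_{j-1}(\zeta_0)$. By Step 1,
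\[
\Gamma_{i-1}-E\prec_iC\sum_{l=i-1}^{j-1}o_l(\zeta_0)\,e^{d_i(\zeta_0,\cdot)},\qquad\Gamma_{j-1}-E\prec_jCo_{j-1}(\zeta_0)\,e^{d_j(\zeta_0,\cdot)}.
\]
So the value and the oscillation of the bracket at $\zeta_0$ are bounded by
\[
C(j-i+1)\big(2\lambda\bar\rho^{-2}\big)^{j-i}(\fb_j^*)^2G_{j-1}(\zeta_0).
\]
Since $2\lambda\bar\rho^{-2}<1$, this is summable in $i$, and \eqref{err} follows.

\emph{Step 3: mean oscillation of the logarithm.} Let $F(\Gamma)=\frac12\log(1+|\Gamma|^2)$. We show that
\begin{equation}\label{cell}
\bE\int_0^1|F(\Gamma_N)-F(\Gamma_0)|(\zeta_t)\dd t\le C\ep.
\end{equation}
For $t\in[0,1]$, let $\mathsf y_t$ be the sign of the integrand, and let $\Xi_j=\Gamma_{j-1}\otimes\Gamma_{j-1}/(1+|\Gamma_{j-1}|^2)$. Extend both by zero to other times. By Taylor's formula, Step 1 and \eqref{err}, the left side of \eqref{cell} equals
\[
\sum_j\bE\int\mathsf y\,\Xi_j:L_j\dd t+O\Big(\sum_j\mathsf n_j^2\Big).
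\]
The processes $\Xi_j$ are bounded. By Step 1, for $s\le\tau_j$,
\[
\|\Xi_{j+1}-\Xi_j\|_2+\|\Xi_j(\cdot+s)-\Xi_j\|_2\le C(\mathsf n_j+\sqrt{\tau_j}).
\]
Hence $(\Pi_j\Xi_j)$ is a chain of norm at most $C$. By \eqref{harnack} and \eqref{lin}, $\Xi_j:L_j$ satisfies \eqref{holder}.

We now make three replacements. First replace $\mathsf y$ by $\Pi_j\mathsf y$, using \eqref{pair}. Then replace $\Xi_j$ by $\Pi_j\Xi_j$, using the Cauchy--Schwarz inequality. Finally replace $L_j$ by $\ell_j\nabla\cdot J_j$, using \eqref{lin}. Each replacement costs at most $C\ep$. By Lemma \ref{cancel}(ii), applied to the chain $(\Pi_j\mathsf y\cdot\Pi_j\Xi_j)$, the remaining sum is at most $C\ep$. This proves \eqref{cell}.

Now let $I=[t_0,t_0+\tau_k]\subset[0,1]$. Work on the canonical space and condition on $\cF_{t_0}$. Shear by $\Theta_{t_0}$, and rescale time by $\tau_k$ and space by $\ell_k$. The new kernel $K(\tau_k\cdot)/K(\tau_k)$ satisfies \eqref{scaling} with the same constants, and $\bD_*$ is unchanged. By \eqref{harnack}, $\Gamma_k$ satisfies the hypothesis we have used for $\Gamma_0$. Hence \eqref{cell} gives
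\begin{equation}\label{cell2}
\bE\Big[\frac1{\tau_k}\int_I|F(\Gamma_N)-F(\Gamma_k)|(\zeta_t)\dd t\Bigm|\cF_{t_0}\Big]\le C\ep.
\end{equation}
In addition, for $0\le s'-s\le\tau_k$,
\begin{equation}\label{cell3}
\bE\big[|F(\Gamma_k(\zeta_{s'}))-F(\Gamma_k(\zeta_s))|\bigm|\cF_s\big]\le C\ep.
\end{equation}
To see this, cut $[s,s']$ into equal pieces on which $d_k\le1$ and apply \eqref{harnack} on each. The number of pieces needed has bounded conditional mean, by the moment bounds for the $\frac14$-H\"older norm of $M$.

\emph{Step 4: exponential integrability.} Let $\mathsf t$ be uniform on $[0,1)$ and independent of $M$. Put $t_k=\tau_k\lfloor\mathsf t/\tau_k\rfloor$ for $k\le N$, and $t_{N+1}=\mathsf t$. For $r\in[k,k+1)$ with $k\le N$, set
\[
s(r)=t_k+(r-k)(t_{k+1}-t_k),\qquad\cG_r=\sigma\big(t_{k+1},M|_{[0,s(r)]}\big),\qquad U_r=F(\Gamma_k(\zeta_{s(r)})).
\]
Put $U_{N+1}=F(\Gamma_N(\zeta_{\mathsf t}))$. The process $U$ is bounded and c\`adl\`ag. It jumps only at integers, by at most $C\ep$, by \eqref{harnack}.

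To pass from $U_r$ to $U_{N+1}$, first follow the path from $s(r)$ to $t_{k+1}$. If $k<N$, then replace $\Gamma_k$ by $\Gamma_{k+1}$, follow the path to $\mathsf t$, and replace $\Gamma_{k+1}$ by $\Gamma_N$. By \eqref{cell3}, \eqref{harnack} and \eqref{cell2}, we get $\bE[|U_{N+1}-U_r|\mid\cG_r]\le C\ep$. By right-continuity this persists for the augmented filtration. For small $\ep$, the John--Nirenberg inequality gives $\bE e^{2U_{N+1}}\le C$, which is the assertion.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{final}

\subsubsection{Proof of Proposition \ref{local}}
Let $\chi$ be smooth with compact support in $(0,1)$. Take finitely many $v_p\in\bR^n$ and times $u_p>\sup\operatorname{supp}\chi$, and let $\omega_0\in\bR$. Put
\begin{gather*}
\mathsf c(\Theta)=\cos\Big(\omega_0+\sum_pv_p\cdot\Theta(u_p)\Big),\qquad\psi(t)=\sum_pK(u_p-t)v_p,\\
\Gamma_0(t,\Theta)=-\frac12\psi(t)\psi(t)^\top\,\mathsf c(\Theta)\int_t^\infty\chi(s)\exp\Big(-\frac12\int_t^s\psi\cdot a_0\psi\Big)\dd s,
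\end{gather*}
with $\Gamma_0=0$ after the support of $\chi$. Multiplying $\chi$ by a small constant ensures $\Gamma_0\prec_0\ep$ on $\bD_*$. Write $\equiv$ for equality up to a constant that does not depend on the admissible martingale. It\^o's formula gives
\begin{equation}\label{start}
\int\chi(t)\,\bE\,\mathsf c(\Theta_t)\dd t\equiv\bE\int\tilde h:\Gamma_0\dd t.
\end{equation}

Let $h$ be a mollification of $a-a_0$ in $(t,y)$, and let $\Gamma_k$ be as in Proposition \ref{hessian}. All $\Gamma_k$ vanish for $t\ge1$, because the operators look only forward in time. Put
\[
\mathfrak e_k=\bE\int_0^1\big(\tilde h:\Gamma_k-\cA_k\cH_k\Gamma_k\big)\dd t.
\]
By \eqref{RG}, $\cS_k\cH_k\Gamma_k=\Gamma_k-\Gamma_{k-1}$ and $\cB_{k-1}\cH_k\Gamma_k=\cH_{k-1}\Gamma_{k-1}$. Lemma \ref{ito} with $\Phi=\cH_k\Gamma_k$ therefore gives $\mathfrak e_k\equiv\mathfrak e_{k-1}$. Also $\cA_0\cH_0\Gamma_0=0$, since $\tau_0=1$. So the left side of \eqref{start} is $\equiv\mathfrak e_N$.

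Since $\cH_N$ is multiplication by $g_N$, the integrand of $\mathfrak e_N$ is bounded by
\[
\big(|\tilde h_t-h(t,Y_t)|+|h(t,Y_t)-\cA_Ng_N(\zeta_t)|\big)|\Gamma_N|+C\eta_N(1+|\Gamma_N|).
\]
The last term comes from the oscillation bound in Proposition \ref{hessian}. As $h$ is Lipschitz, $h(t,Y_t)-\cA_Ng_N(\zeta_t)\to0$ in $L^2(\dd t\otimes\bP)$. Proposition \ref{hessian} now yields
\[
\limsup_{N\to\infty}|\mathfrak e_N|\le C\Big(\bE\int_0^1|(a-a_0-h)(t,Y_t)|^2\dd t\Big)^{1/2}.
\]
The constant $C$ does not depend on the mollification. The right side tends to zero with the mollification parameter, by the equicontinuity of $a$ in $y$. Thus $\int\chi(t)\bE\,\mathsf c(\Theta_t)\dd t$ is the same for any two solutions. Letting $\chi$ concentrate at a point identifies the law of $\Theta_t$. \qed

\subsubsection{Localization}
We still assume \eqref{scaling} for all times. For $s\ge0$ and $\omega\in\Omega$, consider the following \emph{driftless problem}: find a law on $\Omega$ under which $Z=\omega$ on $[0,s]$, and afterwards $Z$ is a martingale with covariance density $a(t,Y_t)$. We use the standard conditioning and splicing of martingale problems at stopping times \cite[Theorems 6.1.2 and 6.1.3]{SV}.

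Let $a$ be bounded, uniformly elliptic, and continuous in $y$ uniformly in $(t,y)$. Solutions exist: the Euler approximations with covariance $a(t,Y_{\delta\lfloor t/\delta\rfloor})$ are tight in $\Omega$, and \eqref{forward} is continuous.

Suppose first that $|a-a_0|\le\ep$. Shifting time and shearing by $\Theta_s$, Proposition \ref{local} determines the law of $\Theta_t$ for $t\in[s,s+1)$. Given $\Theta_{t_1},\dots,\Theta_{t_k}$, the future after $t_k$ solves the problem with initial curve $\Theta_{t_k}$. By induction, all finite-dimensional distributions of $(\Theta_t)$ are determined. So are the laws of $Y$ and of $Z=K^\sharp*Y$. By uniqueness and tightness, the solution depends continuously on $(s,\omega)$.

For general $a$, choose $r>0$ with $|a(t,y)-a(t,y')|\le\ep$ whenever $|y-y'|\le r$. Let $y_0=Y_s$, and let $\bar a$ be $a$ composed with the projection onto the ball of radius $r$ about $y_0$. The previous case applies to $\bar a$, with $a_0(t)=a(t,y_0)$. Any solution for $a$, stopped when $Y$ leaves this ball, can be spliced with the solutions for $\bar a$. It is therefore determined up to that time. Iterate this at the successive exit times, which tend to infinity because $Y$ is continuous. We conclude that the driftless problem is well-posed. By splicing once more, the problem stopped at any stopping time has a unique solution.

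\subsubsection{General kernels and drifts}
Now assume only the hypotheses of Theorem \ref{main}. Write $K(t)=\int e^{-pt}\,\mathsf m(\mathrm dp)$ and choose $p_0>0$ with $\mathsf m([0,p_0])>0$. Replace $\mathsf m|_{[0,p_0]}$ by the multiple of $p^{\gamma_+-1}1_{(0,1)}(p)\dd p$ with the same mass. The resulting kernel $\tilde K$ satisfies \eqref{scaling} for all times. The difference $K-\tilde K$ is smooth on $[0,\infty)$ and vanishes at $0$.

Hence $K=\tilde K+\tilde K*\varphi$, where $\varphi=\tilde K^\sharp*(K-\tilde K)'$ satisfies $\varphi(0)=0$ and $\varphi'\in L^1_{\rm loc}$. The map $Z\mapsto\tilde Z=Z+\varphi*Z$ has an adapted inverse, and $Y_t=\int_0^t\tilde K(t-w)\dd\tilde Z_w$. The process $\tilde Z$ has covariance density $a_x(t,Y_t)$ and drift
\[
\mathsf b_t=b_x(t,Y_t)+(\varphi'*Z)(t),
\]
which is an adapted functional of $\tilde Z$.

Let $S_R$ be the first time at which $t+|Y_t|+\int_0^t|\mathsf b_s|^2\dd s$ reaches $R$. By (iii), $S_R\uparrow\infty$ on every path. By (i) and (ii), $a_x$ agrees up to time $S_R$ with a coefficient of the kind treated above. By Girsanov's theorem, solutions stopped at $S_R$ correspond one-to-one to solutions of the driftless problem stopped at $S_R$. The density is a bounded-energy exponential martingale, given by a fixed functional of $\tilde Z$. So the stopped problem has exactly one solution for each $R$. Letting $R\to\infty$ proves uniqueness.

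Under \eqref{growth}, the Burkholder--Davis--Gundy inequality and Gronwall's lemma bound all moments of $\int_0^{t\wedge S_R}K(t-w)\dd Z_w$, uniformly in $t\le T$ and $R$. Thus the $\beta_0$-H\"older norms of the stopped processes $Z$ on $[0,T]$ are tight. It follows that the probability of $\{S_R\le T\}$ tends to zero. The consistent stopped laws therefore extend to a global solution. The martingale representation theorem provides $W$ on an extension of the probability space. This completes the proof of Theorem \ref{main}. \qed

\subsection{Some remarks on the proof of the main theorem}\label{remarks}

\subsubsection{The continuity of the diffusion coefficient}
Continuity is used only to localize and to approximate $a-a_0$ by a smooth $h$. The bound in Proposition \ref{hessian} depends on $h$ only through $\|h\|_\infty$. This is why no modulus of continuity appears.

\subsubsection{What is not covered}
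Both indices in Assumption \ref{kernel} enter through \eqref{gain}. The argument therefore does not treat bounded kernels, logarithmic singularities, or kernels on the borderline of square integrability. For $K\equiv1$ the result is that of \cite{SV}. Condition (i) of Theorem \ref{main} also excludes, in general, an unbounded $\sigma$ combined with a forcing term that is unbounded at zero. In these cases \cite{Ha} applies under its own assumptions, and we do not know whether continuity of $\sigma$ suffices.

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma \ref{decouple}]
For $s'\le s$, let
\[
\mathsf D^{s'}(u)=\int_{s'}^s\big(K(u-w)-K(s-w)\big)\dd B_w,\qquad u\ge s.
\]
With an independent standard normal vector $\mathsf N$, define
\[
\hat r(s,y)=\bE\,r(s,\ y+\ell_j\mathsf N+\mathsf D^0).
\]
The bound on $\hat r$ follows from \eqref{Vpath}, \eqref{hull} and slow variation. The bound on $\nabla\hat r$ follows by differentiating the density of $\mathsf N$.

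Fix $\zeta\in\bD_k$, $\tau\in[\tau_k,3\tau_k]$ and $s=t+\tau$. Use \eqref{rep} with $t'=t$ and $\nu=0$, and the notation $\mathsf X,\xi$ of Lemma \ref{average}. Put $\varsigma=\sqrt{\tau_j\tau_k}$ and $s'=s-\varsigma$. The curve of $\zeta'$ is
\[
\mathsf X+\mathsf D^{s'}+\mathsf e,\qquad\mathsf e=(\theta-\theta(s))+(\mathsf D^t-\mathsf D^{s'})+\ii K*(\tilde\phi1_{[s,\infty)}).
\]
We make three replacements in $\bE[\cE\,r(\zeta')]$.

\emph{(a) Remove $\mathsf e$.} We have $\mathsf e=K*\phi_{\mathsf e}$ for a drift starting at $s$. By the argument for \eqref{Vpath}, applied at time $s'$ and scale $\varsigma$,
\[
\sqrt{\tau_j}\,\|\phi_{\mathsf e}\|_\infty\le\epsilon:=C\lambda^{(j-k)/2}(1+V_k(\zeta)+\xi).
\]
The imaginary part of $\phi_{\mathsf e}$ satisfies the constraint of $\bD_k$, which leaves a margin of $\frac12\tau_j^{-1/2}$ in $\bD_j$. So $z\mapsto r(s,\mathsf X+\mathsf D^{s'}+z\mathsf e)$ is holomorphic within distance $c/\epsilon$ of $[0,1]$. On that region $V_j\le\lambda V_k(\zeta)+\xi+C$, and $x_j$ is within $C\ell_j(1+V_k(\zeta)+\xi)$ of $\mathsf X$. By Cauchy's inequality, \eqref{hull} and slow variation, removing $\mathsf e$ changes the integrand by at most
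\begin{equation}\label{errorA}
C\rho^{j-k}\,w_k(\zeta)^{1/4}e^{C\xi}(\kappa_j*\mu)(s,\mathsf X).
\end{equation}

\emph{(b) Shorten the weight.} Let $\cE^1$ be defined as $\cE$, with the integrals stopped at $s'$. Then $|\cE-\cE^1|\le C(\varsigma/\tau_k)^{1/2}(1+\xi)$. Replacing $\cE$ by $\cE^1$ again costs at most \eqref{errorA}.

\emph{(c) Shorten the position.} Write $\mathsf X=\mathsf X^1+\mathsf X^2$, where $\mathsf X^2=\int_{s'}^sK(s-w)\dd B_w$. The pair $(\cE^1,\mathsf X^1)$ is independent of $(\mathsf X^2,\mathsf D^{s'})$. The map $f\mapsto\bE[\cE^1f(\mathsf X^1)]$ is integration against a Gaussian density with covariance comparable to $\ell_k^2I$, whose complex centre is within $C\ell_k$ of $\theta(s)$. The variable $\mathsf X^2$ has size $\sqrt\varsigma K(\varsigma)\le C\rho^{j-k}\ell_k$. Differentiating the density, we see that removing $\mathsf X^2$ costs at most
\begin{equation}\label{errorB}
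C\rho^{j-k}w_k(\zeta)^{1/4}\int(\kappa_j*\mu)(s,y)\,\ell_k^{-n}e^{-|y-\theta(s)|/\ell_k}\dd y.
\end{equation}

By \eqref{regress}, the expectation of \eqref{errorA} is also bounded by \eqref{errorB}. Thus, up to the error \eqref{errorB},
\[
P_\tau r(\zeta)\approx\bE[\cE^1r(s,\mathsf X^1+\mathsf D^{s'})].
\]
On the other hand, $P_\tau\hat r(\zeta)=\bE[\cE\,r(s,\mathsf X+\ell_j\mathsf N+\tilde{\mathsf D}^0)]$, where $\tilde{\mathsf D}$ is an independent copy of $\mathsf D$. Apply the same three replacements, with $\mathsf e=\tilde{\mathsf D}^0-\tilde{\mathsf D}^{s'}$ in (a) and with $\mathsf X^2+\ell_j\mathsf N$ in (c). They lead to the same expression. Integrating \eqref{errorB} in $\tau$, as in Lemma \ref{average}, proves the bound on $\cP(r-\hat r)$.

The argument is unchanged after a complex translation of size $c\ell_k$, which adds at most $Cc\tau_k^{-1/2}$ to the imaginary drift. Cauchy's inequality then gives the bound on the gradient.
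\end{proof}

\end{document}
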